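# An integral André–Oort theorem for singular moduli of Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be odd, let $F$ be a polynomial in $n$ variables with coefficients algebraic over $\mathbb F_q(\theta)$, and let $S$ be a finite set of places. We prove that the $n$-tuples of singular moduli of rank 2 Drinfeld $\mathbb F_q[\theta]$-modules at which $F$ is an $S$-unit lie on finitely many special subvarieties on which $F$ has no zero. To do so, we determine at every place the asymptotic size of the norm of $F$ at special points.

## 1. Introduction

Elliptic curves with complex multiplication have integral $j$-invariants, called *singular moduli*. Masser asked how often these numbers are units, and Habegger [Hab15] gave the first answer.

**Theorem 1.1 (Habegger).** *The set of singular moduli that are algebraic units is finite.*

Masser's question arose from the André–Oort problem, which asks which special points lie on a hypersurface $F=0$. Its integral counterpart asks which special points avoid the hypersurface modulo every prime outside a finite set. This is a modular analogue of Ih's conjecture on torsion points [BIR], and Theorem 1.1 is an instance with $F=X$. We solve the integral problem for rank 2 Drinfeld modules in odd characteristic, for every hypersurface in any number of variables.

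Let $q$ be odd, $A=\mathbb F_q[\theta]$ and $k=\mathbb F_q(\theta)$. From now on, a singular modulus is the $j$-invariant of a rank 2 Drinfeld $A$-module over $\bar k$ with complex multiplication (CM). A point of $\mathbb A^n$ is *special* if its coordinates are singular moduli. A *special subvariety* is a component of a variety defined by modular equations $\Phi_N(X_i,X_l)=0$ and equations $X_i=j$ with $j$ a singular modulus. Our main result is:

**Theorem 1.2.** *Let $F\in\bar k[X_1,\dots,X_n]$ and let $S$ be a finite set of places of $k$. The Zariski closure of the set of special points at which $F$ is an $S$-unit is a finite union of special subvarieties disjoint from $\{F=0\}$.*

The exceptions are necessary. If $F$ has no zero on a special subvariety, it restricts to a modular unit, and all its special values there are $S$-units for a suitable $S$.

**Corollary 1.3.** *Let $S$ be finite.*

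1. *For every $\alpha\in\bar k$, only finitely many singular moduli $j$ make $j-\alpha$ an $S$-unit.*
2. *Only finitely many pairs of singular moduli $(j,j')$ make $j-j'$ an $S$-unit.*

Theorem 1.2 follows from a quantitative statement. Write $\log=\log_q$, and fix an embedding $\bar k\subset\mathbb C_v$ for each place $v$. Let $\mathbf P$ and $\mathbf E$ denote Haar probability and average over $\sigma\in\Gamma=\operatorname{Aut}(\bar k/k)$. For a special point $x$, let $h(x)$ be the largest Weil height of a coordinate, and $\delta(x)$ the largest degree of the discriminant of a coordinate. A sequence of special points is *strict* if each proper special subvariety contains only finitely many terms.

**Theorem 1.4.** *Let $F\in\bar k[X_1,\dots,X_n]$ be nonzero, of degree $e_i$ in $X_i$.*

1. *For each finite place $v$ there is $\kappa$ such that every special point $x$ with $F(x)\ne0$ satisfies*
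$$\big|\mathbf E\log|\sigma(F(x))|_v\big|\le\big(2+\log(1+\delta(x))\big)^\kappa .$$
2. *Along every strict sequence of special points,*
$$\mathbf E\log|\sigma(F(x))|_\infty=\sum_i e_i\,h(x_i)+o(h(x)).$$

Ran [Ran] proved the Drinfeld analogue of Theorem 1.1 for odd $q>5$. Anglès, Armana, Bosser and Pazuki [AABP] proved it effectively for all $q$. Baker, Pazuki and Pérez-Piña [BPP] treated $S$-units when $S$ is the set of primes of even degree, and posed the case of an arbitrary finite $S$ as an open question. These results and this question all concern $n=1$ and $F=X_1$.

For elliptic curves, no singular modulus and no difference of two is a unit [BHK, Li]. Herrero, Menares and Rivera-Letelier [HMR] proved the analogue of Corollary 1.3(1) for singular $\alpha$, and for other $\alpha$ under a conjecture on $p$-adic approximation.

We follow Habegger's plan of comparing a lower bound for the height with an upper bound for the proximity to the divisor. The lower bound is in [Ran]. We also use Breuer's André–Oort theorem [Bre]: for odd $q$, the Zariski closure of any set of special points is a finite union of special subvarieties.

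The work lies in the upper bound. Equidistribution alone would not give it, since a few conjugates might be extremely close to the hypersurface. Our main tool is an auxiliary polynomial in the matrices of isogenies of $t$-motives. It uses Frobenius in the spirit of Stepanov's method [Bom], and yields polylogarithmic bounds of the kind that Binyamini [Bin] obtains for foliations in characteristic zero. We combine it with small split primes, as in [Edi, Bre], with inertia groups, as in work on the Tate–Voloch problem [Hab14], and with the comparison of two CM structures in one algebra, as in [GZ]. For $n\ge2$ the closure of the hypersurface meets the cusps, where the height is concentrated, and this needs a separate argument. We do not treat even $q$, and we make no claim of effectivity.

The sections are arranged as follows.

- Section 2 collects facts on isogenies and CM, and fixes our asymptotic language.
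- Section 3 constructs the auxiliary polynomial.
- Section 4 studies singular moduli that are close to each other.
- Section 5 studies conjugates near the cusps.
- Section 6 bounds the proximity and proves the main results.
- The appendix proves a statement on monodromy used in Section 3.

## 2. Isogenies and complex multiplication

Constants $c,C$ and implied constants may depend on $q$, $n$, the place, and any other data declared fixed. For a tuple $y$ in a valued field put
$$H(y)=1+\max_i\log^+|y_i|,$$
with $H=1$ for the empty tuple. We write $\|\cdot\|$ for the Gauss norm. The degree of an element of $A[X]$ is its total degree in $\theta$ and $X$.

### Isogenies as matrices

Let $L\supset k$ be a field. For $g\in L$, let $\phi^g$ be the Drinfeld module with $\phi^g_\theta=\theta+g\tau+\tau^2$. Its $j$-invariant is $g^{q+1}$. Let $t$ be a variable, and let $f^{(m)}$ be obtained from $f\in L(t)$ by raising coefficients to the power $q^m$. Put
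$$M_g=\begin{pmatrix}0&1\\ t-\theta&-g\end{pmatrix}.$$
In the basis $1,\tau$ of the $t$-motive $L\{\tau\}$ [And], morphisms $u:\phi^g\to\phi^{g'}$ correspond bijectively to matrices $U\in\operatorname{Mat}_2(L[t])$ with
$$U^{(1)}M_g=M_{g'}U.\tag{2.1}$$
This correspondence respects sums and composition, and sends $\phi_a$ to the scalar $a(t)$. We have $\deg_tU\le1+\deg_\tau u$, and $\det U\in\mathbb F_q[t]$ has degree $\deg_\tau u$. The matrix $U(\theta)$ is upper triangular, with first diagonal entry the derivative $\partial u$. If $L$ is valued, (2.1) gives
$$\log\|U\|\le C\,H(\theta,g,g').\tag{2.2}$$
If $u\neq0$, then $g'$ and the coefficients of $u$ are separable over $k(g)$.

For monic $N\in A$, we call $j,j'$ *$N$-isogenous* if $\Phi_N(j,j')=0$, that is, if they are linked by an isogeny with kernel $A/N$. The polynomial $\Phi_N$ is absolutely irreducible, is monic of degree at least $|N|_\infty$ in each variable, and has total degree $O(|N|_\infty^2)$ [BPR, §6]. A *modular relation* of *level* $|N|_\infty$ is a polynomial $\Phi_N(X_i,X_l)$, where $N\neq1$ if $i=l$.

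We use two isogeny estimates.

- If $j,j'\in\bar k$ are $N$-isogenous, then $|h(j)-h(j')|\ll1+\deg N$ [BPR, Theorem 3.1].
- Two geometrically isogenous rank 2 modules over a finite extension $L/k$ are linked by an isogeny whose kernel has at most $C([L:k]h)^C$ elements. Here $h\ge1$ bounds the heights of their coefficients [DD, Théorème 1.3].

### Singular moduli

A singular modulus $j$ has an order $\mathcal O=A[\sqrt D]$ in an imaginary quadratic field $K$, and $\delta(j)=\deg D$. By [Hay], $j$ is integral and separable over $A$. Its conjugates, over $k$ or over $K$, are the $j(\Lambda)$ with $[\Lambda]\in\operatorname{Pic}\mathcal O$. The field $K(j)$ is the ring class field, in which $\infty$ splits completely over $K$. The Artin symbol of an ideal or idele $s$ sends $j(\Lambda)$ to $j(s^{-1}\Lambda)$.

An $N$-isogeny changes $\delta$ by at most $2\deg N$. If $\Phi_N(j,j)=0$ with $N\ne1$, then $j$ is singular and $\delta(j)\le\deg N$. Conversely, the endomorphism $\theta+\sqrt D$ gives such a relation of level $|\theta^2-D|_\infty$. By [Ran, Theorem 1.3],
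$$h(j)\ge c\,\delta(j)-C\qquad(c>0).\tag{2.3}$$

Throughout, $\Delta$ is a large parameter and $\ell=\log\Delta$. Let $\deg D\le2\Delta$ and let $\chi$ be the character of $K$. By Weil's theorem, $\sum_{\deg p=m}\chi(p)=O(\Delta q^{m/2})$, unless $\chi(p)=(-1)^{\deg p}$. Treat the primes of degree at most $4\ell$ trivially. With the class number formula [Ros, Chapter 17], this gives
$$\prod_{\deg p\le m}\Big(1-\frac{\chi(p)}{|p|_\infty}\Big)^{-1}\ll\ell,\qquad \ell^{-1}|D|_\infty^{1/2}\ll\#\operatorname{Pic}\mathcal O\ll\ell\,|D|_\infty^{1/2}.\tag{2.4}$$
Given boundedly many such discriminants and an even $m\ge\ell^2$, the same character sums show that $\gg q^m/m$ primes of degree $m$ split in all the fields and divide none of the discriminants. We call these primes *good*.

The next lemma removes a variable.

**Lemma 2.1.** *Let $R\supset\mathbb F_q$ be a field, and let $F,P\in R[\theta,X_1,\dots,X_n]$ have degree at most $d$, where $d\ge2$. Suppose that $P$ is monic in $X_n$, $P(x)=0$ and $F(x)\ne0$. Then there is $G\in R[\theta,X_1,\dots,X_{n-1}]$ of degree at most $d^C$ such that $G(x)\ne0$ and*
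$$\log|G(x)|\le\log|F(x)|+d^CH(\theta,x)$$
*for every absolute value trivial on $R$.*

*Proof.* Let $\sum b_iT^i$ be the characteristic polynomial of multiplication by $F$ modulo $P$. Then $\sum b_i(x)F(x)^i=0$. Take $G=b_s$, with $s$ least such that $b_s(x)\ne0$. Then $G(x)=-\sum_{i>s}b_i(x)F(x)^{i-s}$. ∎

### Sequences

Most estimates will be proved by considering a sequence of counterexamples. We fix a nonprincipal ultrafilter on the indices $\nu$, suppress $\nu$, and understand statements and limits along the ultrafilter. *Fixed* means independent of $\nu$. Numbers of variables are always fixed. Valued fields contain $k$ and induce on it a fixed absolute value, either trivial or some $|\cdot|_v$.

A *scale* is a pair $(d,Y)$ with $d\ge2$ and $Y\ge1$. A quantity is *polynomial* if it is at most $d^c$ for some fixed $c$, and *superpolynomial* otherwise. An element $a$ is

- *moderate* if $\log|a|\le d^cY$ for some fixed $c$;
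- *negligible* if $\log|a|\le-d^cY$ for every fixed $c$.

We write $a\equiv b$ if $a-b$ is negligible. For rational functions and matrices we use the Gauss norm.

The moderate elements form a valuation ring whose maximal ideal consists of the negligible ones. If a product of polynomially many factors is negligible, so is its smallest factor. A nonzero element of $A$ of polynomial degree is not negligible. An assertion about every member of a varying finite family holds uniformly, because it applies to the worst member.

## 3. An auxiliary polynomial

**Lemma 3.1.** *Let $\xi$ be a moderate point of affine space. There is an $\mathbb F_q$-irreducible variety $\mathcal W$ of polynomial degree with the following property: a polynomial over $\mathbb F_q$ of polynomial degree is negligible at $\xi$ if and only if it vanishes on $\mathcal W$.*

We call $\mathcal W$ the *envelope* of $\xi$.

*Proof.* Say that $\xi$ is near a variety if every polynomial of polynomial degree vanishing on it is negligible at $\xi$. This holds for the whole space. Choose $\mathcal W$ irreducible, of polynomial degree and of least dimension, with $\xi$ near $\mathcal W$.

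Suppose that $P$ has polynomial degree and is negligible at $\xi$, but does not vanish on $\mathcal W$. By Bézout's theorem, $\mathcal W\cap\{P=0\}$ has polynomially many components $\mathcal W_i$, each of polynomial degree. The polynomials of degree at most $\deg\mathcal W_i$ vanishing on $\mathcal W_i$ cut it out. Among them, let $P_i$ maximize $|P_i(\xi)|$.

In a fixed number of variables, the Nullstellensatz holds with polynomial bounds for exponents and degrees [Kol]. Hence $\prod P_i(\xi)$ is negligible. So the product is nonempty and some $P_i(\xi)$ is negligible. By the Nullstellensatz again, $\xi$ is near $\mathcal W_i$, contradicting minimality. ∎

The envelope of a coordinate projection of $\xi$ is the closure of the projection of $\mathcal W$.

We shall work in valued fields $L$ that satisfy, for a fixed $e\ge1$,
$$\Big|\sum_{i<Q/e}c_i^Q\theta^i\Big|\ge q^{-eQ}\max_i|c_i|^Q\qquad(c_i\in L,\ Q\text{ a power of }q).\tag{S}$$
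There are two sources of such fields.

**(a)** *Extensions of $k_v$ with bounded ramification index.* At $v=\infty$, the nonzero terms in (S) have distinct absolute values. At finite $v$, the same holds after expanding in powers of a uniformizer $\theta-\zeta$ with $\zeta\in\bar{\mathbb F}_q$.

**(b)** *The separable closure of a fixed finitely generated extension of $k$, trivially valued.* Here $\theta^{1/Q}$ has degree at least $Q/e$ over $L$ for a fixed $e$.

**Theorem 3.2.** *Let $L$ satisfy (S), and let $y$ be a moderate point over $L$ having $g_1,\dots,g_s$ among its coordinates. For $1\le i\le r$, let $U_i$ be the matrix of an isogeny $\phi^{g_{a(i)}}\to\phi^{g_{b(i)}}$ over $L$ of polynomial $\tau$-degree. Assume one of the following:*

- *(I) $r=s$, $a(i)=b(i)=i$, and every $U_i$ has trace zero;*
- *(II) the $b(i)$ are distinct, and none of them is an $a(i')$.*

*If the envelope of $(\theta,y)$ has dimension at most $r$, then some modular relation of polynomial level is negligible at $(g_1^{q+1},\dots,g_s^{q+1})$.*

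*Proof.* Let $\mathcal V$ be the envelope and $r_0\le r$ its dimension. Its function field $\mathcal K$ contains $k$.

*Step 1: relations on $\mathcal V$.* Regard $j_a=g_a^{q+1}$ as elements of $\mathcal K$, and suppose they satisfy a modular relation. We show that they satisfy one of polynomial level, which is then negligible at our point.

If $j_a$ is singular, then $[k(j_a):k]\le\deg\mathcal V$. So $|D|_\infty$ is polynomial by (2.4), and $\theta+\sqrt D$ gives the relation. Now suppose $\Phi_N(j_a,j_b)=0$ with $a\ne b$. If $j_a$ is transcendental over $k$, then
$$|N|_\infty\le[k(j_a,j_b):k(j_a)]\le(q+1)\deg\mathcal V.$$
Otherwise $g_a,g_b$ are algebraic of degree and height at most $\deg\mathcal V$, and [DD] applies.

We may therefore assume that the modules $\phi^{g_a}$ over $\bar{\mathcal K}$ have no CM and are pairwise non-isogenous. We derive a contradiction.

*Step 2: independence of the matrices.* By (2.2), the point $\xi=(\theta,y,t,U_1,\dots,U_r)$ over $L(t)$ is moderate. Here each $U_i$ lies in a space of dimension $n_0$: the traceless matrices in case (I), and all matrices in case (II). Let $\mathcal W$ be the envelope of $\xi$.

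A polynomial in $t$ is negligible exactly when its coefficients are. Hence $\mathcal W$ dominates $\mathcal V\times\mathbb A^1$ and defines a prime ideal $\mathcal J\subset\mathcal K(t)[U]$. We claim that $\mathcal J$ contains no nonzero polynomial that is homogeneous in each $U_i$.

Let $\tau$ act on $\mathcal K(t)[U]$ by twisting coefficients and by
$$U_i\mapsto M_{g_{b(i)}}U_iM_{g_{a(i)}}^{-1}.$$
For $P\in\mathbb F_q[\theta,y,t,U]$, (2.1) gives $(\tau P)(\xi)=P(\xi)^{(1)}$. If $P$ has degree at most $\deg\mathcal W$ and vanishes on $\mathcal W$, then $(t-\theta)^{\deg P}\tau P$ is negligible at $\xi$, so it vanishes on $\mathcal W$. Such $P$ cut out $\mathcal W$. Thus $\tau\mathcal J\subset\mathcal J$.

Choose $\Psi_a\in\mathrm{GL}_2(\mathcal K^{\rm sep}[[t]])$ with $\Psi_a^{(1)}=M_{g_a}\Psi_a$. The Galois group of $\mathcal K$ acts by $\gamma\Psi_a=\Psi_a\rho_a(\gamma)$, where $\rho_a$ is the representation on the $\theta$-adic Tate module. The coordinates $Z_i=\Psi_{b(i)}^{-1}U_i\Psi_{a(i)}$ are fixed by $\tau$.

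Consider the $\mathcal K^{\rm sep}((t))$-span of the elements of $\mathcal J$ of a given multidegree. It is $\tau$-stable. Its reduced echelon basis with respect to the monomials in the $Z_i$ is therefore fixed by $\tau$, and has coefficients in $\mathbb F_q((t))$. The span is also Galois-stable, so it is stable under
$$Z_i\mapsto\rho_{b(i)}(\gamma)^{-1}Z_i\,\rho_{a(i)}(\gamma).$$
By Lemma A.1 it is stable under $\mathrm{SL}_2^s$.

Since $\|\det U_i\|=1$ at $\xi$, the zero set of this span contains a tuple of invertible matrices. In both cases, $\mathrm{SL}_2^s$ and the scalings together act transitively on such tuples over an algebraically closed field. The span is therefore zero, which proves the claim.

*Step 3: construction.* Let $w=(w_1,\dots,w_{r_0})$ be coordinates forming a transcendence basis of $\mathcal K$. Let $d_1\ge1$ be a polynomial bound for the $\deg_tU_i$. For $Q=q^m$ put
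$$n_1=\lfloor Q/(3e)\rfloor,\qquad n_2=\lfloor Q/(3erd_1)\rfloor .$$
Define
$$\mathbf c_a=M_{g_a}^{(m-1)}(\theta)\cdots M_{g_a}^{(1)}(\theta)\binom{1}{-g_a}.$$
Its entries have degree at most $Q$ in $\theta,g_a$. It is nonzero over $\mathcal K$, because the displayed matrices are invertible. It spans the image of $M_{g_a}^{(m-1)}(\theta)\cdots M_{g_a}(\theta)$. Iterating (2.1) therefore shows that the linear form
$$\Lambda_i(U)=\det\big(U\mathbf c_{a(i)},\,\mathbf c_{b(i)}\big)$$
vanishes at $U_i^{(m)}(\theta)$. In both cases $\Lambda_i$ is nonzero over $\mathcal K$. Write it as $\alpha_iu_{i0}+\sum_{l\ge1}\alpha_{il}u_{il}$, with $\alpha_i\ne0$ in $\mathcal K$.

We seek a nonzero $P\in\mathbb F_q[w,t,U]$ of degree at most $n_2$ in each $w_l$, of degree at most $n_1$ in $t$, and homogeneous of degree $n_2$ in each $U_i$. We require that $P(w^Q,\theta,U)$ vanish identically over $\mathcal V$ after the substitution
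$$u_{i0}\mapsto-\sum_{l\ge1}\alpha_{il}u_{il},\qquad u_{il}\mapsto\alpha_iu_{il}\quad(l\ge1).$$
There are $\gg n_1n_2^{r_0+(n_0-1)r}$ unknown coefficients. After substitution there are $\ll n_2^{(n_0-2)r}$ monomials, whose coefficients have degree $O(Qn_2)$ in $(\theta,y)$. By [Cha], functions of this degree on $\mathcal V$ form a space of dimension $\ll(\deg\mathcal V)(Qn_2)^{r_0}$. So $P$ exists as soon as
$$n_1n_2^r>C(\deg\mathcal V)Q^{r_0}.$$
Since $r_0\le r$, this holds for some $Q\asymp d_1^r\deg\mathcal V$, which is polynomial.

Put $f(t)=P(\xi)\in L[t]$. Then $\deg f\le n_1+rn_2d_1<Q/e$, and
$$f^{(m)}(\theta)=P\big(w^Q,\theta,U^{(m)}(\theta)\big).$$
By homogeneity and the construction, $\prod_i\alpha_i^{n_2}\cdot f^{(m)}(\theta)$ is negligible. No $\alpha_i$ is negligible, so $f^{(m)}(\theta)$ is. By (S), $f$ is negligible. Thus $P\in\mathcal J$, contradicting Step 2. ∎

### Isogenous points on a hypersurface

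**Corollary 3.3.** *Let $L$ satisfy (S), and let $F\in A[Z_1,\dots,Z_m,X_1,\dots,X_n]$ have polynomial degree. Let $z\in L^m$ and $x^0,\dots,x^{m+n}\in L^n$ be moderate, with $x_i^a=(g_i^a)^{q+1}$ and $g_i^a\in L$. Suppose there are isogenies $\phi^{g_i^0}\to\phi^{g_i^a}$ over $L$ of polynomial $\tau$-degree.*

*If $F(z,x^a)\equiv0$ for all $a$, but $F(z,X)\not\equiv0$, then a modular relation of polynomial level is negligible at the tuple $(x_i^a)_{i,a}$.*

*Proof.* On the envelope of $(\theta,z,(g_i^a))$, each block $(g_i^a)_i$ is algebraically dependent over $k(z)$. Its dimension is thus at most
$$1+m+(m+n+1)(n-1)=(m+n)n.$$
Apply case (II) of Theorem 3.2. ∎

**Corollary 3.4.** *Let $\Omega\supset k$ be algebraically closed, and let $x\in\Omega^n$ satisfy no modular relation. For $s\ge0$, let $x_i^s$ be $N_{s,i}$-isogenous to $x_i$, where $\deg N_{s,i}=cs+O(1)$ with $c>0$. Then the points $x^s$ are Zariski dense.*

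*Proof.* Suppose they lie on a hypersurface with coefficients $z$. Let $L$ be the separable closure of $k(z,x)$, trivially valued. Apply Corollary 3.3 at scale $(\nu,1)$ to $x^0,x^\nu,x^{2\nu},\dots$. We get a modular relation $\Phi_N(x_i^{a\nu},x_l^{b\nu})=0$ with $\deg N\ll\log\nu$.

The hypothesis on $x$ forces $i=l$ and $a\ne b$. Without CM, every isogeny between two given modules is a multiple of the cyclic one. Hence
$$\deg N\ge|\deg N_{a\nu,i}-\deg N_{b\nu,i}|\gg\nu,$$
a contradiction. ∎

The following consequence will be applied to inertia groups, both at finite places and at cusps.

**Proposition 3.5.** *Fix a field $R\supset\mathbb F_q$ and a prime $p$ of $A$. Let $L\supset R$ be algebraically closed and valued, with $R$ trivially valued. Let $F\in R[\theta,X]$ have bounded degree, and let $x\in L^n$ have bounded $H(x)$. Suppose that $F(x)\ne0$ and $\lambda=-\log|F(x)|\to\infty$. Suppose also that there are integers $c_i\ge0$, with minimum $0$, such that:*

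1. *for each fixed $s\geq 0$ there is $x^s$ with $|F(x^s)|=|F(x)|$ and with $x_i^s$ being $p^{2\max(0,s-c_i)}$-isogenous to $x_i$;*
2. *$\Phi_N(x_i,x_i)\ne0$ whenever $N\ne1$ is fixed and $c_i$ is bounded.*

*Then there is $G\in R[\theta,X]$ of bounded degree, which is a modular relation or omits some $X_i$, such that $G(x)\ne0$ and $-\log|G(x)|\gg\lambda$.*

*Proof.* Suppose not. The elements $a$ with $\lim\lambda^{-1}\log|a|\le0$ form a valuation ring. Its residue field $\Omega$ is algebraically closed and contains $k$. Denote reduction by a bar. By our supposition, for $G$ of the stated kind, $\overline{G(x)}=0$ implies $G(x)=0$.

Let $I\neq\emptyset$ be the set of $i$ with $c_i$ bounded. A modular relation holding at $\bar x_I$ would hold at $x$. By (2) it would involve two different variables, and Lemma 2.1 would supply $G$. So $\bar x_I$ satisfies no modular relation.

The points $\bar x^s$ lie on $\bar F=0$ and agree with $\bar x$ outside $I$. By Corollary 3.4, $\bar F(X_I,\bar x_{I^c})$ is identically zero. Thus every coefficient of $F$, viewed as a polynomial in $X_I$, vanishes at $x$. This contradicts $F(x)\ne0$. ∎

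## 4. Arithmetic near the diagonal

Fix a place $v$ and a scale $(d,Y)$. Let $g\in\mathbb C_v$ have $H(g)\le Y$. Let $\mathcal D_g$ be the ring of moderate matrices $Z\in\operatorname{Mat}_2(\mathbb C_v[t])$, of any degree, with $Z^{(1)}M_g\equiv M_gZ$.

If $f\in\mathbb C_v(t)$ and $f^{(1)}\equiv f$, then $f$ is congruent to an element of $\mathbb F_q(t)$. Indeed, $\|f\|\le1$, the reduction $f_0$ of $f$ lies in $\mathbb F_q(t)$, and $\|f-f_0\|=\|f^{(1)}-f\|$. In particular, the trace and determinant of $Z\in\mathcal D_g$ are congruent to elements of $\mathbb F_q[t]$ of no greater degree.

**Lemma 4.1.** *Let $Z\in\mathcal D_g$.*

1. *For a prime $p$ of $A$, the number $\mu=\max_{p(\zeta)=0}\|Z(\zeta)\|$ is either at least $q^{-CY}$ or negligible. In the second case $Z\equiv p(t)Z'$ with $Z'\in\mathcal D_g$, and $\mu=0$ if $Z$ is the matrix of an endomorphism.*
2. *Suppose $Z$ has polynomial degree. If $\det Z\equiv0$, then $Z\equiv0$. If $\det Z$ is congruent to an element of $\mathbb F_q^\times$, then $Z\equiv\operatorname{diag}(c,c^q)$ with $c\in\mathbb F_{q^2}^\times$ and $c^{q-1}g\equiv g$.*
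3. *Elements of $\mathcal D_g$ of polynomial degree commute up to negligible error.*

*Proof.* (1) We have $\|M_g(\zeta)^{\pm1}\|\le q^{CY}$ and $\|Z^{(1)}(\zeta^q)\|=\|Z(\zeta)\|^q$. Hence $\mu\le\max(\epsilon,q^{CY}\mu^q)$, where $\epsilon$ is negligible, and is zero for an endomorphism. Divisibility follows by Lagrange interpolation.

(2) Let $(a,b)$ be the first row of $Z$. The defining congruence says that the second row is congruent to $\big((t-\theta)b^{(1)},\,a^{(1)}-gb^{(1)}\big)$, and that
$$a^{(2)}-a\equiv g^qb^{(2)}-gb^{(1)},\qquad t(b^{(2)}-b)\equiv\theta^qb^{(2)}-\theta b+g(a-a^{(1)}).$$
Write $a=\sum c_{2i}t^i$ and $b=\sum c_{2i+1}t^i$. Then $c_i^{q^2}-c_i$ is congruent to a polynomial in $c_{i+1},c_{i+2}$ without constant term, whose coefficients have size at most $q^{CY}$.

Let $i_0$ be the largest index with $|c_{i_0}|\ge1$. For $i>i_0$ we have $|c_i|=|c_i^{q^2}-c_i|$. Descending induction shows that these $c_i$ are negligible, since we lose a factor $q^{CY}$ only polynomially many times. If no $i_0$ exists, then $Z\equiv0$.

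Otherwise $c_{i_0}$ is congruent to an element of $\mathbb F_{q^2}^\times$. The coefficient of $t^{i_0}$ in
$$\det Z\equiv aa^{(1)}-gab^{(1)}-(t-\theta)bb^{(1)}$$
is then congruent to $\pm c_{i_0}^{q+1}$. Both assertions follow, the condition on $g$ coming from the second displayed congruence.

(3) These matrices are upper triangular at $t=\theta$, up to negligible error. So the determinant of a commutator is negligible at $\theta$. It is congruent to an element of $\mathbb F_q[t]$ of polynomial degree, which must therefore be zero. Apply (2). ∎

**Lemma 4.2.** *Let $g\equiv g'$. Suppose that endomorphisms of $\phi^g$ and $\phi^{g'}$ have the same derivative $\alpha\ne0$ and have traceless matrices $U\equiv U'$, of any degree. Then $g=g'$.*

*Proof.* Put $\eta=|g-g'|$ and $\Pi_m=M_g^{(m-1)}(\theta)\cdots M_g^{(1)}(\theta)$, and define $\Pi_m'$ likewise. These matrices and their inverses have norm at most $q^{Cq^mY}$. For $R_m=\Pi_m'^{-1}\Pi_m$ we have $R_1=1$ and
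$$\|R_{m+1}-R_m\|\le(q^{CY}\eta)^{q^m}.$$
For each index $\nu$ in a set of the ultrafilter, $R_m$ thus converges to a matrix $R$ with $\|R-1\|\le q^{CY}\eta^q$.

By (2.1),
$$U'^{(1)}(\theta)R_m-R_mU^{(1)}(\theta)=\Pi_m'^{-1}\,(U'-U)^{(m)}(\theta)\,\Pi_m .$$
The right side tends to zero as $m\to\infty$, so $R$ intertwines $U^{(1)}(\theta)$ and $U'^{(1)}(\theta)$. By (2.1) at $t=\theta$, their eigenlines for $-\alpha$ are spanned by $(1,-g)^{\mathsf T}$ and $(1,-g')^{\mathsf T}$. Since $R$ carries one line to the other, $\eta\le q^{CY}\eta^q$. Hence $\eta=0$. ∎

Say that a special point has *bounded conductor at $v$* if $v=\infty$, or if the conductors of its coordinates have bounded valuation at $v$. Its ring class fields then have bounded ramification index at $v$. This remains so after adjoining the roots $g=j^{1/(q+1)}$ and boundedly many isogenies between the resulting modules. Indeed, over $K(g,g')$ the Galois group multiplies an isogeny by roots of unity in $K$. So (S) is available.

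**Proposition 4.3.** *Let $x$ be special, with $\delta(x)$ polynomial in $d$. Let $F\in A[X]$ have polynomial degree, with $F(x)\ne0$. Suppose that $F=X_1-X_2$, or that $x$ has bounded conductor at $v$. Then, for some fixed $\kappa$,*
$$-\log|F(x)|_v\le d^\kappa H(x).$$

*Proof.* Take $Y=H(x)$ and suppose $F(x)\equiv0$.

First let $F=X_1-X_2$. Choose $(q+1)$-th roots $g\equiv g'$ of $x_1,x_2$. Let $U,U'\in\mathcal D_g$ be the matrices of $\sqrt D,\sqrt{D'}$. They are traceless, and commute up to negligible error by Lemma 4.1. Hence $UU'\equiv b\in\mathbb F_q[t]$, with $b^2=DD'$. Evaluation at $\theta$ fixes the sign: $b(\theta)=\sqrt D\sqrt{D'}$. Now $DU'\equiv bU$, and these endomorphisms have equal derivatives. Lemma 4.2 gives $x_1=x_2$, a contradiction.

In the other case we use induction on $n$, starting with the trivial case $n=0$. The envelope of $(\theta,g_1,\dots,g_n)$ lies in a hypersurface. By case (I) of Theorem 3.2, some $\Phi_N(x_i,x_l)$ of polynomial level is negligible. It is a product of polynomially many differences of singular moduli, so it vanishes by the first case.

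If $i\ne l$, apply Lemma 2.1 with $P=\Phi_N$. If $i=l$, then $|D|_\infty$ is polynomial for $x_i$. The minimal polynomial of $x_i$ then has polynomial degree, by (2.4) and Brown's estimate (5.1) below, and we use it as $P$. Either way we contradict the induction hypothesis. ∎

The next result applies at distances much greater than those excluded by Proposition 4.3.

**Proposition 4.4.** *Let $\Delta\to\infty$ and use a scale $(\ell,Y)$. Let $j\ne j'$ be singular moduli with $\delta(j),\delta(j')\le2\Delta$. Suppose that $\delta(j)$ and $\omega$ are superpolynomial. Then*
$$\mathbf P\big(H(\sigma j)\le Y,\ -\log|\sigma j-\sigma j'|_v\ge\omega Y\big)\le q^{-\ell^6}.$$

*Proof.* Suppose not. Let $K_0=KK'$ be the compositum of the CM fields. After conjugating $(j,j')$, the event defines a subset $B$ of density $\beta>q^{-\ell^6}$ in the abelian group $\operatorname{Gal}(K_0(j,j')/K_0)$. Choose an even $m\in[4\ell^6,4\ell^6+2)$. Let $\mathcal P$ be the set of primes of $K_0$ above good primes of degree $m$, with Frobenius elements $\sigma_{\mathfrak p}$.

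The constant field of $K_0(j,j')$ lies in $\mathbb F_{q^2}$, as one sees at $\infty$. So characters that come from the constant field are trivial on all $\sigma_{\mathfrak p}$. By Weil's theorem, every other character has average $O(\Delta mq^{-m/2})$ on them. Fourier expansion shows that the proportion of pairs $(\sigma,\mathfrak p)$ with $\sigma,\sigma\sigma_{\mathfrak p}\in B$ is at least $\beta^2/2$. After another conjugation, we may assume that $1\in B$ and that $\sigma_{\mathfrak p}\in B$ for at least $\Delta^3$ primes $\mathfrak p$ above distinct primes $p$.

Choose $(q+1)$-th roots $g\equiv g'$ of $j,j'$, and $g_{\mathfrak p}\equiv g'_{\mathfrak p}$ of $\sigma_{\mathfrak p}j,\sigma_{\mathfrak p}j'$. Let $U,U'$ be the matrices of $\sqrt D,\sqrt{D'}$. Let $V_{\mathfrak p},V'_{\mathfrak p}$ be the matrices of the isogenies $\phi^g\to\phi^{g_{\mathfrak p}}$ and $\phi^{g'}\to\phi^{g'_{\mathfrak p}}$ whose kernels are the $\mathfrak p$-torsion. Their determinants lie in $\mathbb F_q^\times p(t)$, and
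$$Z_{\mathfrak p}=\operatorname{adj}(V'_{\mathfrak p})V_{\mathfrak p}\in\mathcal D_g$$
has degree $O(m)$.

For a root $\zeta$ of $p$, let $z$ be a vector of norm one in $\ker V_{\mathfrak p}(\zeta)$. If $r\in A$ is congruent to $\sqrt D$ modulo $\mathfrak p$, then $U-r(t)$ factors through $V_{\mathfrak p}$. Hence
$$U(\zeta)z=r(\zeta)z.\tag{4.1}$$

*Claim.* Let $Z\in\mathcal D_g$ be traceless of degree $O(\Delta)$, with $Z^2\equiv c\in\mathbb F_q[t]$. Suppose that for at least $\Delta^2$ of our primes, some such $z$ is an eigenvector of $Z(\zeta)$ up to negligible error. Then $DZ\equiv bU$ for some $b\in\mathbb F_q[t]$ with $b^2=Dc$.

To prove this, write $UZ+ZU\equiv2b$ with $b\in\mathbb F_q[t]$. The polynomial $b^2-Dc$ has degree $O(\Delta)$ and vanishes at all these $\zeta$, so it is zero. Thus $T=DZ-bU$ satisfies $T^2\equiv0$ and $UT\equiv-TU$. If $T\not\equiv0$, then $U$ preserves the image line of $T$, so $UT\equiv\epsilon T$ for a moderate $\epsilon\in\mathbb C_v(t)$ with $\epsilon^2\equiv D$. Twisting gives $\epsilon^{(1)}\equiv\epsilon$. Then $D$ is a square in $\mathbb F_q(t)$, which is false. This proves the claim.

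Now apply Lemma 4.1(1) to each $Z_{\mathfrak p}$ at $p$. One of its two alternatives holds for at least half of the primes.

*Case 1: $Z_{\mathfrak p}$ is negligible at all roots of $p$.* By Lemma 4.1(2), $Z_{\mathfrak p}\equiv p(t)\operatorname{diag}(c,c^q)$ with $c\in\mathbb F_{q^2}^\times$. The same $c$ occurs for $\gg\Delta^3$ primes. Replace $g'$ by $c^{q-1}g'\equiv g$, and $V'_{\mathfrak p}$ by $V'_{\mathfrak p}\operatorname{diag}(c,c^q)$. For these primes, $V'_{\mathfrak p}$ is now congruent to a constant multiple of $V_{\mathfrak p}$.

Thus $z$ also satisfies the analogue of (4.1) for $U'$, up to negligible error. The claim gives $DU'\equiv bU$ with $b^2=DD'$, so $D\sqrt{D'}=\pm b\sqrt D$. Comparing eigenvalues on $z$ shows that the plus sign holds modulo $\mathfrak p$, and hence exactly. Lemma 4.2 gives $j=j'$, a contradiction.

*Case 2: $Z_{\mathfrak p}(\zeta)\not\equiv0$ for some root $\zeta$.* Since $Z_{\mathfrak p}(\zeta)z=0$, the traceless part $Z^0_{\mathfrak p}(\zeta)$ is not negligible and has eigenvector $z$. Let $Z$ be one of the $Z^0_{\mathfrak p}$. By Lemma 4.1, $Z^2\equiv c\ne0$ with $\deg c=O(m)$, and $cZ^0_{\mathfrak p}\equiv c_{\mathfrak p}Z$ with $c_{\mathfrak p}\in\mathbb F_q[t]$.

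If $p\nmid c$, then $c_{\mathfrak p}(\zeta)\ne0$. So the claim applies, and $DZ\equiv bU$ with $b^2=Dc$. If $D\nmid b$, then $U$ is negligible at all roots of some prime. By Lemma 4.1(1), it is divisible by that prime, contrary to $\operatorname{End}\phi^g=A[\sqrt D]$. Hence $c=D(b/D)^2$ has degree at least $\delta(j)$. This is impossible, since $m$ is polynomial. ∎

## 5. Singular moduli near the cusps

In this section $v=\infty$.

### Counting conjugates

Let $\Lambda\subset K$ be a lattice with order $\mathcal O=A[\sqrt D]$. Define $\mathrm n(\Lambda)\in k^\times$, up to constants, by $\Lambda\bar\Lambda=\mathrm n(\Lambda)\mathcal O$. The product of the successive minima is $\operatorname{vol}\Lambda=|\mathrm n(\Lambda)||D|^{1/2}$. Choose a shortest nonzero vector $w$, and let $a\in A$ be the monic multiple of $w\bar w/\mathrm n(\Lambda)$. Put
$$\Im\Lambda=\operatorname{vol}\Lambda/|w|^2=|D|^{1/2}/|a| .$$
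We also write $\Im j$ for $\Im\Lambda$ when $j=j(\Lambda)$. Brown's formulas [Bro, Theorem 2.8.2] give
$$H(j)\asymp\Im j.\tag{5.1}$$

The ideal $w\Lambda^{-1}$ is primitive of norm $a$. So the number of classes with a given $a$ is at most
$$\rho(a)=\#\{b\bmod a: a\mid b^2-D\}.$$
This function is multiplicative. We have $\rho(p^i)=1+\chi(p)$ for $p\nmid D$ and $i\ge1$, and $\rho(p^i)\le2|p|^{\lfloor i/2\rfloor}$ in all cases.

**Lemma 5.1.** *If $\delta(j)\le\Delta$, then $\mathbf P(H(\sigma j)\ge Y)\ll\ell^C/Y$. In particular $h(j)\ll\Delta^2$.*

*Proof.* Let $r_m$ count the ideals of $\mathcal O_K$ whose norm has degree $m$. The logarithmic derivative of the zeta function gives $mr_m\le2\sum_{i=1}^mq^ir_{m-i}$. By (2.4),
$$\frac{r_m}{q^m}\le\frac2m\prod_{\deg p\le m}\Big(1-\frac1{|p|}\Big)^{-1}\Big(1-\frac{\chi(p)}{|p|}\Big)^{-1}\ll\ell .$$
Also $\sum_{a\mid D^\infty}\rho(a)/|a|\le\prod_{p\mid D}(1+C/|p|)\ll\ell^C$. Hence $\sum_{\deg a=m}\rho(a)\ll\ell^Cq^m$. Divide by the class number and use (5.1). ∎

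**Proposition 5.2.** *Let $\delta(j),\delta(j')\le\Delta$. Put $Y_0=q^{\ell^3}$ and $\mu=\min(\Im\sigma j,\Im\sigma j')$. Then*
$$\mathbf E[\mu\,1_{\mu\ge Y_0}]\ll\Delta^{-\ell/10}+|N|^{-1/3}(1+h(j)).$$
*Here $N$ has least degree such that $j,j'$ are $N$-isogenous. The last term is omitted if the CM fields differ.*

*Proof.* Suppose first that $K\ne K'$. Let $\gamma$ fix $KK'$, and let $\gamma_0$ be trivial on $K'$ but not on $K$. Then $\gamma_0\gamma\gamma_0^{-1}\gamma^{-1}$ fixes $KK'(j')$ and acts on $K(j)$ as $\gamma^{-2}$. So, given $\sigma j'$, the distribution of $\sigma j$ is invariant under fourth powers in $\operatorname{Pic}\mathcal O$.

Take an even $m\in[\ell^2,\ell^2+2)$ and a class $\Lambda$ with $\Im\Lambda\ge Y_0$. If $\mathfrak p$ lies above a good prime $p\nmid a$ of degree $m$, then $p^4w$ is primitive in $\mathfrak p^4\Lambda$. Since $\Im\Lambda>|p|^4$, it is the shortest vector up to constants. The new class has invariant $ap^4$, so it arises from $O(\Delta)$ pairs $(\Lambda,\mathfrak p)$.

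In each coset of the fourth powers, the classes with $\Im\Lambda\ge Y_0$ thus have proportion $O(\Delta mq^{-m})$. Since $\mathbf E\,\Im\sigma j'\ll\Delta^2$, the bound follows.

Now let $K=K'$. It suffices to average over $K$, since the argument also applies to a conjugate pair. Let $\Lambda,\Lambda'$ be lattices for $j,j'$, with conductors $f,f'$. Put $f_0=\gcd(f,f')$ and $V=|ff'/f_0|\operatorname{vol}\mathcal O_K$.

The conjugate pairs are $(\mathfrak s\Lambda,\mathfrak s\Lambda')$ with $[\mathfrak s]\in\operatorname{Pic}(\mathcal O\cap\mathcal O')$. The stabilizer has at most $\#\mathcal O_K^\times$ elements, so there are $\gg V/\ell$ pairs. To each pair attach shortest vectors $w,w'$, invariants $a,a'$, the values $y,y'$ of $\Im$, and
$$\xi=w'\bar w/\mathrm n(\mathfrak s)\in\mathfrak b:=\Lambda'\bar\Lambda .$$
The norm of $\xi$ determines $aa'$, and $|\xi|^2/\operatorname{vol}\mathfrak b=V/(yy')$. Let $\xi_0$ be a shortest vector of $\mathfrak b$. We distinguish three kinds of pairs, writing $\mathrm d(\cdot)$ for the number of monic divisors.

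*(a) Pairs with $\xi\in k\xi_0$.* Choose $\alpha\in k\xi_0$ such that $\Lambda\subset\alpha^{-1}\Lambda'$ has cyclic quotient $A/N_1$. Then $|N_1|\ge|N|$. For $e\mid N_1$, let $\Lambda_e$ be the intermediate lattice with $\Lambda_e/\Lambda\cong A/e$.

The vectors $w$ and $\alpha^{-1}w'$ are proportional over $k$, and each is primitive in its lattice. So $\alpha^{-1}w'=w/e$, up to a constant, for some $e\mid N_1$. Therefore
$$\mu\le\sqrt{yy'}=y\,|e|\,|N_1|^{-1/2}\le|N_1|^{-1/2}\,\Im(\mathfrak s\Lambda_e).$$
By (5.1) and [BPR], the average of $\Im(\mathfrak s\Lambda_e)$ is $O(1+h(j)+\deg N_1)$. Summing over $e$ gives $O\big(|N|^{-1/3}(1+h(j))\big)$.

*(b) Pairs for which $\rho(a)\mathrm d(a)$, or its analogue for $a'$, exceeds $T=Y_0^{1/8}$.* With $\eta=1/\ell$,
$$\sum_{\deg a\le\Delta}\frac{\rho(a)(\rho(a)\mathrm d(a))^\eta}{|a|}\le\prod_{\deg p\le\Delta}\Big(1+\frac C{|p|}\Big)\prod_{p\mid D}\big(1+C|p|^{\eta-1}\big)\le\Delta^C .$$
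For the last product, separate the primes of degree at most $\ell$ from the others. These pairs thus contribute at most $\Delta^CT^{-\eta}=\Delta^{C-\ell/8}$.

*(c) The remaining pairs.* Fix $y,y'\ge Y_0$. Since $\xi\notin k\xi_0$, its length is at least the second minimum of $\mathfrak b$. So there are $O(V/(yy'))$ possible $\xi$. Each gives at most $T^2$ factorizations of $aa'$, and each factorization gives at most $T^2$ pairs of this kind. Summing over the $O(\Delta^2)$ values of $(y,y')$, the contribution is $O(\Delta^2\ell T^4/Y_0)$. ∎

### Orders of contact

Let $C_a$ be the Carlitz polynomials, and let $\mathbf e(z)$ be the Carlitz exponential rescaled in $z$ to have period lattice $A$. Near the cusp, $j(z)=J(\mathbf e(z))$, where $J(W)\in A((W^{1-q}))$ has leading term $-W^{q-1}$ [Gek]. For $0\ne a\in A$ and $b\in k$, the expansion of $j(az+b)$ is
$$\xi_{a,b}=J\big(C_a(W)+\mathbf e(b)\big)\in\mathbb C_\infty((1/W)).$$
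We call these series *branches*. Substituting $C_N(W)$ for $W$ turns $\xi_{a,b}$ into $\xi_{Na,b}$. All roots of $\Phi_N(\xi_{Na,b},X)$ are branches.

**Lemma 5.3.** *For all $n,e$ there is $C_0\ge0$ with the following property. If $F\in\mathbb C_\infty[X_1,\dots,X_n]$ has degree at most $e$ and $\xi$ is an $n$-tuple of branches, then $F(\xi)=0$ or*
$$\deg_WF(\xi)\ge-C_0\max_i\deg_W\xi_i .$$

*Proof.* For nonconstant polynomials $P_1,P_2$, the difference $J(P_1)-J(P_2)$ is $P_1^{q-1}-P_2^{q-1}$ times a series of degree zero. So the difference of two distinct branches has nonnegative degree. After the substitution above, it follows that a modular relation evaluated at branches is zero or has nonnegative degree.

We use induction on $n$, constants being trivial. Take a sequence of counterexamples with $C_0\to\infty$, and write $\xi_i=\xi_{a_i,b_i}$. Normalize an absolute value by $\log|f|=\deg_Wf/\max_i\deg_W\xi_i$. Then $H(\xi)$ is bounded and $-\log|F(\xi)|\to\infty$.

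Put $r=\min_i\operatorname{ord}_\theta a_i$ and $c_i=\operatorname{ord}_\theta a_i-r$. The isometric automorphism $W\mapsto W+\mathbf e(\theta^{-r-s})$ adds $a_i\theta^{-r-s}$ to $b_i$. It therefore moves $\xi_i$ by a $\theta^{2\max(0,s-c_i)}$-isogeny.

Apply Proposition 3.5 with $R=\mathbb C_\infty$. The resulting $G$ cannot be a modular relation, by the first paragraph. By induction, it cannot omit a variable either. ∎

**Proposition 5.4.** *Fix $F\in A[X]$ and $c>0$. There is $c'$ with the following property. Let $x$ be special, with $\delta(x)\le\Delta$ and $F(x)\ne0$. Let $I\ni1$ be such that each $x_i$ with $i\in I$ is $N_i$-isogenous to $x_1$, where $|N_i|\le\Delta^c$. If*
$$H(x_1)=H(x)\ge\Delta^{c'}H(x_{I^c}),$$
*then $-\log|F(x)|\le c'H(x)$.*

*Proof.* Put $N=\prod N_i$. Consider the system $\Phi_{N_i}(X_1,X_i)=0$ for $i\in I\setminus\{1\}$. With $X_1=\xi_{N,0}$, it has $\Delta^{O(1)}$ solutions $\xi$, all tuples of branches.

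By avoiding $\Delta^{O(1)}$ hyperplanes, choose a linear form $\mathcal L(X_I)$, with coefficients in $A$ of degree $O(\ell)$, such that $\mathcal L(x)\ne0$ and $\deg_W\mathcal L(\xi)=\max_i\deg_W\xi_i$ for every $\xi$. Take an integer $C_0$ from Lemma 5.3 and put $f=F\mathcal L^{C_0+1}$. Each $f(\xi,x_{I^c})$ is zero or has positive degree in $W$.

The characteristic polynomial of $f$ modulo the system lies in $A[X_1,X_{I^c}][T]$ and has degree $\Delta^{O(1)}$. After substituting $x_{I^c}$, write it as $T^s\sum_ib_i(X_1)T^i$ with $b_0\ne0$. All its nonzero roots have positive degree in $W$, so $\deg b_0>\deg b_i$ for $i\ge1$.

All coefficients of the $b_i$ have logarithmic size at most $\Delta^{O(1)}H(x_{I^c})$. By Proposition 4.3, the leading coefficient of $b_0$ has logarithmic size at least $-\Delta^{O(1)}H(x_{I^c})$. For large $c'$ we obtain $|b_0(x_1)|>|b_i(x_1)|$ for all $i\ge1$. The nonzero root $f(x)$ therefore satisfies $|f(x)|>1$. Finally, $\log|\mathcal L(x)|\ll H(x)$. ∎

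## 6. Bounding the proximity

### Away from the cusps

**Proposition 6.1.** *Fix a place $v$ and let $\Delta\to\infty$. Let $x$ be special, with $\delta(x)\le\Delta$ and bounded conductor at $v$. Let $F\in A[X]$ have degree polynomial in $\ell$, with $F(x)\ne0$. Then*
$$\mathbf E\Big[\log^+\frac1{|F(\sigma x)|_v}\cdot1_{H(\sigma x)\le q^{\ell^4}}\Big]$$
*is polynomial in $\ell$.*

*Proof.* We take $d=\ell$. By Lemma 2.1 and induction, we may assume that no two coordinates satisfy a modular relation of polynomial level. The loss in that lemma has polynomial average over our range, by Lemma 5.1. At finite places, $H=1$.

Call $i$ *small* if $\delta(x_i)$ is polynomial, and *large* otherwise. Let $z$ be the tuple of small coordinates. View $F$ as a polynomial in the large variables. One of its coefficients is nonzero at $z$. By Proposition 4.3, it is not negligible at $\sigma z$ for any scale $(\ell,Y)$ with $Y\ge H(\sigma z)$. If no index is large, this and Lemma 5.1 finish the proof.

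Otherwise let $\omega$ be superpolynomial, let $Y\ge1$, and put
$$B=\{\sigma:H(\sigma x)\le Y,\ -\log|F(\sigma x)|_v\ge\omega Y\}.$$
We claim that $\mathbf P(B)\le q^{-\ell^5}$.

Let $K_0$ be the compositum of the CM fields. Choose an even, polynomial $m\ge2\ell^6+\sum_{i\text{ small}}\delta(x_i)$. By the pigeonhole principle, there is a set $\mathcal P$ of at least $q^{\ell^6}$ primes of $K_0$, above distinct good primes of degree $m$, whose Frobenius elements agree on $z$.

For large $i$, the map $\mathfrak p\mapsto\sigma_{\mathfrak p}x_i$ is injective on $\mathcal P$. Otherwise the order of $x_i$ would contain an element of norm $pp'$, up to a constant, with $p\ne p'$. Since $2m<\delta(x_i)$, that element would lie in $A$, which is impossible.

Call $(\mathfrak p_0,\dots,\mathfrak p_n)\in\mathcal P^{n+1}$ *admissible* if, for $a\ne b$, no large coordinate of $\sigma_{\mathfrak p_a}x$ is $N$-isogenous to a large coordinate of $\sigma_{\mathfrak p_b}x$ with $|N|_\infty\le\Delta$. By injectivity, the other tuples have proportion $O(\Delta^3q^{-\ell^6})$.

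Fix an admissible tuple, and suppose that $\sigma\sigma_{\mathfrak p_a}\in B$ for all $a$. These $n+1$ conjugates have the same small coordinates. Their large coordinates are linked by isogenies of $\tau$-degree $2m$. At scale $(\ell,Y)$, Corollary 3.3 gives a negligible modular relation of polynomial level among the large coordinates.

This relation does not hold exactly, by admissibility, by our first reduction, and by the definition of large. So one of its linear factors $\sigma j-\sigma j'$ is negligible and nonzero. The pair $(j,j')$ belongs to a list of $O(\Delta^3)$ pairs independent of $\sigma$, and each pair satisfies the hypotheses of Proposition 4.4. Such $\sigma$ therefore have probability $O(\Delta^3q^{-\ell^6})$. By Jensen's inequality,
$$\mathbf P(B)^{n+1}\le\mathbf E\Big(\frac1{\#\mathcal P}\sum_{\mathfrak p}1_B(\sigma\sigma_{\mathfrak p})\Big)^{n+1}\ll\Delta^3q^{-\ell^6}.$$
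This proves the claim.

On $B$, Proposition 4.3 with $d=\Delta$ bounds the integrand by $\Delta^\kappa Y$. For $Y\le q^{\ell^4+1}$, the range $Y/q<H(\sigma x)\le Y$ thus contributes at most
$$\omega Y\,\mathbf P\big(H(\sigma x)>Y/q\big)+\Delta^\kappa Yq^{-\ell^5}\ll\omega\ell^C .$$
There are $O(\ell^4)$ ranges. So the average is at most $\omega\ell^C$ for every superpolynomial $\omega$. If it were superpolynomial, taking $\omega$ to be its square root would give a contradiction. ∎

### Finite places

*Proof of Theorem 1.4(1).* The upper bound for the average follows from the integrality of $x$. After scaling, $F$ is integral over $A[X]$. Applying the argument of Lemma 2.1 to an integral equation, we reduce the lower bound to $F\in A[X]$.

We use induction on $n$. Take a sequence with $\Delta=\delta(x)\to\infty$. We must show that $\mathbf E(-\log|F(\sigma x)|_v)$ is polynomial in $\ell$.

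For $F=X_1-X_2$, Propositions 4.3 and 4.4 bound the average by $\omega+\Delta^\kappa q^{-\ell^6}$ for every superpolynomial $\omega$. This proves the result for differences. By factoring, it holds for every fixed modular relation.

For general $F$, let $p$ be the prime of $v$, let $b_i$ be the valuation of the conductor of $x_i$, and put $b=\max b_i$. If $b$ is bounded, use Proposition 6.1. Suppose then that $b\to\infty$.

Let $\epsilon$ be a nonsquare unit of $k_v$. The field $L_0=k_v(\sqrt\epsilon,\sqrt p)$ contains every CM field $K_i$. Put $\eta=(1+\sqrt\epsilon)(1+\sqrt p)$. Its trace to $k_v$ is $4$, and its trace to each quadratic subfield generates the ring of integers there.

For fixed $s\ge0$, let $\gamma_s$ be an automorphism over $L_0$ lifting the local Artin symbol of $1+p^{b-s}\eta$. It acts on the lattice of $x_i$ through a unit $1+p^{b-s}\eta_i$ at $p$, where $\eta_i$ generates $\mathcal O_{K_i}\otimes A_p$ over $A_p$. On that lattice, $p^{b_i}\eta_i$ is an integral matrix that is nonzero modulo $p$. By the theory of elementary divisors, $\gamma_sx_i$ is $p^{2\max(0,s-b+b_i)}$-isogenous to $x_i$.

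Since $\gamma_s$ is an isometry, Proposition 3.5 applies with $R=\mathbb F_q$ and $c_i=b-b_i$. Its second hypothesis holds because $b_i\to\infty$ when $c_i$ is bounded. The same is true for every conjugate of $x$. Hence there is a fixed $C$ such that, for all $\sigma$,
$$-\log|F(\sigma x)|_v\le C\Big(1+\sum_G-\log|G(\sigma x)|_v\Big).$$
Here $G$ runs over the finitely many elements of $A[X]$ of degree at most $C$ that are nonzero at $x$ and that either are modular relations or omit a variable. Each term has polynomial average, by the case already treated or by induction. ∎

### The infinite place

For nonzero $F\in\mathbb C_\infty[X]$ with partial degrees $e_i$, put
$$\lambda_F(y)=\log\|F\|+\sum_ie_i\log^+|y_i|-\log|F(y)|\ \ge0 .$$
This is a local height for the closure of $\{F=0\}$ in $(\mathbb P^1)^n$. It is additive in $F$.

*Proof of Theorem 1.4(2).* By [Bre], a fixed nonzero polynomial vanishes at only finitely many terms of a strict sequence. Since $h(x_i)=\mathbf E\log^+|\sigma x_i|$, we must prove
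$$\mathbf E\,\lambda_{\sigma F}(\sigma x)=o(h(x)).\tag{6.1}$$
All conjugates of $F$ divide one nonzero element of $A[X]$, so we may assume $F\in A[X]$. We use induction on $n$, constants being trivial.

Put $\Delta=\delta(x)$, so that $h(x)\gg\Delta$ by (2.3). Write $H_i=H(\sigma x_i)$. Along a strict sequence, the least level of an isogeny between two coordinates tends to infinity. Lemma 5.1 and Proposition 5.2 therefore give
$$\mathbf E\min(H_i,H_l)=o(h(x))\qquad(i\ne l).\tag{6.2}$$

By Proposition 6.1 and Lemma 5.1, the range $H(\sigma x)\le q^{\ell^4}$ contributes $\ell^{O(1)}$ to (6.1). By symmetry, it remains to treat the range $H_1=H(\sigma x)>q^{\ell^4}$.

Let $I$ be the set of $i$ such that $x_i$ is isogenous to $x_1$ with level polynomial in $\Delta$. Take $c'$ from Proposition 5.4.

Suppose that $H_1<\Delta^{c'}H_i$ for some $i\notin I$. Proposition 4.3 gives $\lambda_F(\sigma x)\le\Delta^C\min(H_1,H_i)$, and both $\Im\sigma x_1$ and $\Im\sigma x_i$ exceed $q^{\ell^3}$. By Proposition 5.2 and the definition of $I$, these $\sigma$ contribute $o(1)$.

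For the remaining $\sigma$, Proposition 5.4 gives $\lambda_F(\sigma x)\ll H_1$. Let $F_0(X_2,\dots,X_n)$ be the coefficient of $X_1^{e_1}$ in $F$, and put
$$E(\sigma)=1+\lambda_{F_0}(\sigma x)+\sum_{i\ge2}H_i .$$
If $H_1>CE(\sigma)$ with $C$ large, the term $X_1^{e_1}F_0$ dominates the others at $\sigma x$, and so $\lambda_F(\sigma x)\ll E(\sigma)$. If $H_1\le CE(\sigma)$, the same bound follows from $\lambda_F(\sigma x)\ll H_1$.

In this range $H_i=\min(H_1,H_i)$. By (6.2) and induction, the integral of $E$ over it is $o(h(x))$. As the ultrafilter was arbitrary, (6.1) follows. ∎

### The main theorem

We can now prove Theorem 1.2, which we recall.

**Theorem.** *The Zariski closure of the set of special points at which $F$ is an $S$-unit is a finite union of special subvarieties disjoint from $\{F=0\}$.*

*Proof.* Let $Z$ be a component of the closure. It is special by [Bre], and $F$ is not identically zero on it. Suppose that $F$ has a zero on $Z$. We may enlarge $S$, and we assume $\infty\in S$.

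The normalization of $Z$ is a product of smooth affine curves $\mathcal C_i$, each with a finite coordinate map $\pi_i:\mathcal C_i\to\mathbb A^1$. On the product of their smooth completions,
$$\operatorname{div}F=\mathcal E-\sum_i\operatorname{pr}_i^*B_i .$$
Here $\mathcal E\ne0$ is effective without boundary components, and $B_i$ is supported at the cusps.

The degree of $B_i$ is the intersection number of $\mathcal E$ with a fibre in direction $i$. It is nonnegative, and vanishes exactly when $\mathcal E$ is pulled back from the other factors. So $T=\{i:\deg B_i>0\}$ is nonempty, and $\mathcal E$ is the pullback of a divisor $\mathcal E_T$ on $\prod_{i\in T}\bar{\mathcal C}_i$.

Let $F_T$ be obtained from $F$ by fixing general points in the factors outside $T$. Then $F/F_T$ and its inverse are regular on $\prod\mathcal C_i$, hence integral over $\bar k[(\pi_i)_i]$. After enlarging $S$, their values above special points are $S$-units.

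We can therefore choose a sequence $y\in\prod_{i\in T}\mathcal C_i$ that eventually leaves every proper closed subset over $\bar k$, with $\pi(y)$ special and $F_T(y)$ an $S$-unit. The sequence $\pi(y)$ is strict. By the theory of heights on curves [BG],
$$h_{\mathcal E_T}(y)=\sum_{i\in T}\Big(\frac{\deg B_i}{\deg\pi_i}+o(1)\Big)h(\pi_i(y_i))\gg h(\pi(y)).\tag{6.3}$$

On the other hand, $F_T(y)$ is an $S$-unit and $\pi(y)$ is integral. So the local heights of $y$ with respect to $\mathcal E_T$ vanish outside a fixed finite set of places of $k$.

Let $G$ be the norm of $F_T$ under $\pi$, a nonzero polynomial. The divisor $\mathcal E_T$ is at most the pullback of the closure of the zero divisor of $G$ in $(\mathbb P^1)^T$. By Theorem 1.4(1), (2.3) and (6.1), each remaining place contributes at most $o(h(\pi(y)))$. This contradicts (6.3). ∎

*Proof of Corollary 1.3.* Part (1) is the case $F=X-\alpha$. For part (2), it suffices to see that every special subvariety of $\mathbb A^2$ of positive dimension meets the diagonal. This is clear for the plane and for horizontal and vertical lines. The curve $\Phi_N=0$ contains $(j,j)$ whenever $j$ has CM by $A[\sqrt{cN}]$, where $c\in\mathbb F_q^\times$ is a nonsquare. ∎

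## Appendix A. Monodromy of several Drinfeld modules

**Lemma A.1.** *Let $\mathcal K/k$ be finitely generated. Suppose that $\phi^{g_1},\dots,\phi^{g_s}$ are defined over $\mathcal K$, and that over $\bar{\mathcal K}$ they have no CM and are pairwise non-isogenous. Then the Zariski closure of the image of their $\theta$-adic representations $(\rho_1,\dots,\rho_s)$ contains $\mathrm{SL}_2^s$.*

*Proof.* We use two theorems over finitely generated fields. The image of each $\rho_a$ is open in $\mathrm{GL}_2(\mathbb F_q((t)))$ [Pin, Theorem 0.1]. Modules with isomorphic rational Tate modules are isogenous [Tag, Tam].

After a finite extension of $\mathcal K$, the closure $G$ is connected. We work over an algebraic closure of $\mathbb F_q((t))$. The image $\bar G$ of $G$ in $\mathrm{PGL}_2^s$ surjects onto each factor.

Suppose that it does not surject onto the pair of factors $a,b$. By Goursat's lemma, its image there is the graph of a bijection, and so is a three-dimensional quotient of $\mathrm{SL}_2$. Every surjection $\mathrm{SL}_2\to\mathrm{PGL}_2$ is, up to conjugation, a power of Frobenius followed by the canonical map. Put $\iota=\operatorname{tr}^2/\det$, and let $p_0$ be the characteristic. After possibly exchanging $a$ and $b$, we get
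$$\iota\circ\rho_a=(\iota\circ\rho_b)^{p_0^i}\qquad\text{for some }i\ge0.$$

For large $m$ prime to $p_0$, the image of $\rho_a$ contains $\operatorname{diag}(1+t^m,1)$. There $\iota=4+t^{2m}/(1+t^m)$, which is not a $p_0$-th power. Hence $i=0$.

The determinant characters agree, because $\det M_g=\theta-t$ for every $g$. So the traces agree up to sign, and hence agree on an open subgroup. On that subgroup both representations are absolutely irreducible, so they are isomorphic. The two modules are then geometrically isogenous, a contradiction.

A subgroup of a product of nonabelian simple groups that surjects onto every pair of factors is the whole product. Thus $\bar G=\mathrm{PGL}_2^s$, and the derived group of $G$ is $\mathrm{SL}_2^s$. ∎
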